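\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage[left=3.2cm,right=3.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\les}{\lesssim}

\numberwithin{equation}{section}

\begin{document}

\title[A Lyapunov functional for surface diffusion]
{A Lyapunov functional for the surface diffusion equation and application to the regularity of graphs}
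\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find a weighted elastic energy which decreases along the planar surface diffusion flow
as long as the curve is a graph, whatever its slope. It leads to an interior curvature
estimate with an absolute constant. Hence a graph cannot become singular before it overturns,
and every ancient entire graph is a straight line. We also obtain an optimal scale-invariant
condition for global existence, and we show that every sufficiently tall bump overturns.
\end{abstract}

\maketitle

\section{Introduction}

Surface diffusion is the motion of the boundary of a solid caused by the migration of atoms
along this boundary. The model is due to Mullins~\cite{Mullins}, who used it to describe
grooves on heated metals. We consider the planar case, where the boundary is an oriented
curve $\gamma(t)$. Denote by $s$ the arclength and by $\theta$ the tangent angle, and set
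$$
\tau=(\cos\theta,\sin\theta),\qquad \nu=(-\sin\theta,\cos\theta),\qquad \kappa=\theta_s .
$$
The law of motion prescribes the normal velocity $V=\partial_t\gamma\cdot\nu$:
\begin{equation}\label{SD}
V=-\kappa_{ss}.
\end{equation}
For the graph of a function $f=f(t,x)$, this is the equation
\begin{equation}\label{SDg}
\partial_t f+\partial_x\bigg(\frac{1}{\sqrt{1+f_x^2}}\,
\partial_x\bigg(\frac{f_{xx}}{(1+f_x^2)^{3/2}}\bigg)\bigg)=0 .
\end{equation}
It is invariant under $f\mapsto\lambda^{-1}f(\lambda^4t,\lambda x)$, so the slope is a critical
quantity. The length decreases, but this is a supercritical piece of information.

\smallbreak

The study of the Cauchy problem for graphs goes back to Baras, Duchon and Robert~\cite{BDR}.
For closed curves, local existence and the stability of circles were proved by Elliott and
Garcke~\cite{EG} and by Escher, Mayer and Simonett~\cite{EMS}, and Wheeler~\cite{Wheeler}
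gave an explicit smallness condition. Asai~\cite{Asai} solved \eqref{SDg} locally in time for
data with H\"older continuous slope. At the critical level, Koch and Lamm~\cite{KL} constructed
global smooth solutions when the initial slope is small.

Much less is known for large solutions, because the equation has no maximum principle.
Giga and Ito showed that embeddedness and convexity can be lost~\cite{GI1,GI2}, and Elliott and
Maier-Paape~\cite{EMP} constructed graphs which overturn. True singularities also occur: the
lemniscate of Bernoulli shrinks to a point~\cite{EGMWW}. By the results of Dziuk, Kuwert and
Sch\"atzle~\cite{DKS} and Chou~\cite{Chou}, the elastic energy $\int\kappa^2\dd s$ is unbounded near a
singular time. This criterion is subcritical and does not say which shapes can become singular.
A conjecture attributed to Giga (see~\cite{EGMWW}) asserts that a closed curve which stays embedded
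exists for all time. For graphs, the corresponding question is the following one.

\smallbreak
\begin{center}
\emph{Can the curvature blow up while the curve is still a graph?}
\end{center}
\smallbreak

\noindent To our knowledge, this was open even for solutions with bounded slope. The question is tied to
the classification of ancient solutions. Special ancient solutions, such as equilibria and
travelling waves, have been studied in~\cite{EGMWW} and by Rybka and Wheeler~\cite{RW}.

\smallbreak

We shall prove that the answer is negative, with no assumption on the size of the slope.
To explain the method, recall that
$$
\ddt\int\kappa^2\dd s=-2\int\kappa_{ss}^2\dd s+3\int\kappa^2\kappa_s^2\dd s .
$$
The last term is usually absorbed by means of a smallness assumption. Here we insert a weight
depending on $\theta$, chosen so that the whole derivative is a sum of squares. The weight is
built from an arc which translates under \eqref{SD} and which has vertical inflection points at
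both ends. On this arc $\kappa^2=w(\theta)$, where
\begin{equation}\label{ode}
-w''=\frac{2\cos\theta}{\sqrt{w}},\quad w>0\quad\text{in }\Big(-\frac\pi2,\frac\pi2\Big),
\qquad w\Big(\pm\frac\pi2\Big)=0 .
\end{equation}

\begin{definition}\label{D:main}
$i)$ Let $w$ be the even solution of \eqref{ode} given by Lemma~\ref{L:profile} below. We set
$$
m(\theta)=\frac{\cos\theta}{w(\theta)},\qquad \beta(\theta)=\frac{2\cos\theta}{w(\theta)^{3/2}} .
$$
We shall see that $2/5\le m\le 2/3$. At the points of a curve where $|\theta|<\pi/2$, we set
\begin{equation}\label{defPQ}
P=\kappa_{ss}+\frac\beta2\kappa^3,\qquad Q=\kappa\kappa_s-\frac{w'}{2w}\kappa^3,\qquad
\cD=2mP^2+4m'PQ+3m\beta Q^2 .
\end{equation}

$ii)$ A \emph{solution} of \eqref{SD} is a smooth family of immersions $\gamma(t,\cdot)$ of an open
interval or a circle, whose normal velocity is $-\kappa_{ss}$. It is \emph{proper} in the cylinder
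$$
\cC_r(t_0,X_0)=[t_0-r^4,t_0]\times\{X\in\R^2\,;\,|X-X_0|\le r\}
$$
if it is defined for $t_0-r^4\le t\le t_0$ and if the set of those $(t,\alpha)$ for which
$(t,\gamma(t,\alpha))$ lies in this cylinder is compact.

$iii)$ A \emph{regular ancient solution} is a solution $\gamma\colon(-\infty,0]\times\R\to\R^2$ such that
$\partial_t\gamma=V\nu$, the curve $\gamma(0,\cdot)$ is parametrized by arclength, and
$\partial_s^j\kappa$ is bounded for each $j\ge0$.
\end{definition}

\begin{theorem}\label{T1}
There are absolute constants $\delta\in(0,\pi)$ and $c,C_0,C_1,\ldots>0$ with the following properties.
\begin{enumerate}[i)]
\item (Lyapunov functional) For every smooth solution of \eqref{SDg} which is periodic in $x$,
\begin{equation}\label{lyap}
\ddt\int m(\theta)\kappa^2\dd s+\int\cD\dd s=0\qquad\text{and}\qquad
\cD\ge c\Big(P^2+\frac{Q^2}{\sqrt{\cos\theta}}\Big),
\end{equation}
where the integrals are taken over one period.
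\item (Liouville theorem) A regular ancient solution such that $\sup\theta-\inf\theta\le\pi+\delta$
is a straight line at rest.
\item (Interior estimate) Let $\gamma$ be a solution which is proper in $\cC_r(t_0,X_0)$. Assume that the values
taken by $\tau$ in this cylinder do not cover any closed arc of length $\pi+\delta$ of the unit circle.
Then, at time $t_0$ and wherever $\gamma=X_0$,
$$
|\partial_s^j\kappa|\le C_j\,r^{-j-1}\qquad\text{for all }j\ge0 .
$$
\end{enumerate}
\end{theorem}

Statement $i)$ is an algebraic identity, proved in Section~\ref{S:energy}. Looking for sums of squares
by integration by parts is a familiar method for higher order equations, see J\"ungel and
Matthes~\cite{JM}; the new point is the choice of the weight. Statement $ii)$ requires more work, because
$\int\cD\dd s$ is not coercive: it vanishes on the periodic curve obtained by gluing reflected copies of the
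translating arc. However, this curve is not smooth, and we use this fact in Section~\ref{S:curvature} to recover
coercivity after integration in time. Statement $iii)$ then follows from the rescaling and doubling method
of Pol\'a\v{c}ik, Quittner and Souplet~\cite{PQS}. Some condition on the tangent is necessary, since
the tangent angle of the shrinking lemniscate has oscillation $3\pi/2$.

For graphs the condition on $\tau$ always holds, which gives the following result.

\begin{corollary}\label{C:graphs}
Every smooth solution of \eqref{SDg} on $(0,T)\times\R$ satisfies
\begin{equation}\label{universal}
|\partial_s^j\kappa(t,x)|\le C_j\,t^{-(j+1)/4}\qquad\text{for all }j\ge0 .
\end{equation}
Every smooth solution of \eqref{SDg} on $(-\infty,0)\times\R$ is of the form $f(t,x)=ax+b$.
\end{corollary}
\begin{proof}
A graph is proper in $\cC_r(t_0,X_0)$ as soon as it is defined on the corresponding time interval, and its
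tangent lies in a half-circle. Apply statement $iii)$ and let $r\uparrow t_0^{1/4}$ in the first case,
$r\to\infty$ in the second one.
\end{proof}

Neither a bound on the slope nor a condition at infinity is assumed here. The analogous statements are false for
the curve shortening flow, which has the well-known ancient solution $\sinh y=e^{-t}\cos x$.

\smallbreak

We turn to the Cauchy problem, which we state for periodic data. With integrals taken over one period, set
$$
\cE(f)=\int m(\theta)\kappa^2\dd s,\quad \cL(f)=\int(1-\cos\theta)\dd s,\quad
c_*=2\int_0^{\pi/2}\!\sqrt{m(\theta)(1-\cos\theta)}\dd\theta .
$$
Thus $\cL(f)$ is the length minus the period, and the product $\cE\cL$ is scale invariant.

\begin{theorem}\label{T:Cauchy}
Let $f_0$ be smooth and periodic, and let $f$ be the maximal smooth periodic solution of \eqref{SDg}
with initial value $f_0$, defined on $[0,T)$.
\begin{enumerate}[i)]
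\item If $T<\infty$, then, as $t\to T$, the graph of $f(t)$ converges smoothly to a curve which has a vertical
tangent. In particular the curvature stays bounded and $\|f_x(t)\|_{L^\infty}\to\infty$.
\item If $\cE(f_0)\cL(f_0)<c_*^2$, then $T=\infty$ and $f(t)$ converges to a constant. This is false if $c_*$ is
replaced by any larger number.
\item There is an absolute constant $\Lambda$ such that, if $a<b$, $f_0(a)=f_0(b)$ and
$$
\max_{[a,b]}|f_0-f_0(a)|\ge\Lambda(b-a),
$$
then $T\le\Lambda(b-a)^4$.
\end{enumerate}
\end{theorem}

The condition in $ii)$ holds, for instance, if $\cL(f_0)\int\kappa^2\dd s\le8/5$ at time zero. Controlling the tangent by
a product of this kind is a classical idea; see Miura and Rupp~\cite{MR} for related thresholds for the elastic flow,
along which the elastic energy decreases by definition. Statement $iii)$ shows that overturning is not confined to special
data: it occurs for $Af_0$ whenever $f_0$ is not constant and $A$ is large.

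We do not prove Giga's conjecture in full, since the tangent of an embedded curve may turn by
much more than $\pi$ in a small disc. We do obtain it in two cases.

\begin{theorem}\label{T:closed}
Let $\gamma$ be a maximal solution of \eqref{SD} on $[0,T)$, made of closed embedded curves which bound
domains $\Omega(t)$. Assume either that every $\Omega(t)$ is convex, or that every $\Omega(t)$ is star-shaped
with respect to a fixed point whose distance to $\gamma(t)$ is bounded below by a positive constant.
Then $T=\infty$.
\end{theorem}

These two theorems are proved in Section~\ref{S:Cauchy}. The following conventions are used throughout.

\begin{notation}
\begin{enumerate}[i)]
\item We write $\gamma=(x,y)$ and $u=\cos\theta$, so that $\mathrm{d}x=u\dd s$. Primes on $w$ and $m$ are derivatives
in $\theta$. On a curve, $w$, $m$, $\beta$ and their derivatives are evaluated at the tangent angle.
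\item A \emph{point} of a solution is a pair $p=(t,\alpha)$. We set
$$
M(p)=\max_{0\le j\le3}|\partial_s^j\kappa(p)|^{1/(j+1)} .
$$
If $M(p)>0$, to \emph{rescale at $p$} means to translate $p$ to the origin of space-time and to multiply lengths
by $M(p)$ and times by $M(p)^4$. Afterwards $M(p)=1$.
\item We write $A\les B$ if $A\le CB$ for an absolute constant $C$.
\end{enumerate}
\end{notation}

\section{Preliminaries}\label{S:prelim}

This section contains the construction of the weight and three general lemmas about solutions.

We call \emph{trajectory} the path of a point of the curve which moves with velocity $V\nu$. Along
trajectories one has the classical formulas
\begin{equation}\label{evol}
\partial_t(\mathrm{d}s)=-\kappa V\dd s,\qquad \partial_t\theta=V_s,\qquad \partial_t\kappa=V_{ss}+\kappa^2V .
\end{equation}
In particular, the length $L$ of a closed or periodic solution satisfies $L'=-\int\kappa_s^2\dd s$.
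The enclosed area, or the mean value of $f$, is conserved.

\begin{lemma}\label{L:profile}
Problem \eqref{ode} has an even solution $w\in C^2([-\pi/2,\pi/2])$, smooth in the open interval, such that
\begin{equation}\label{wbounds}
\frac32u\le w\le\frac52u,\qquad \frac{1}{2\sqrt u}\le\beta\le\frac{2}{\sqrt u},\qquad
\Big|\frac{m'}{m}\Big|\le\frac56 .
\end{equation}
Moreover,
\begin{equation}\label{mode}
m''+m=m\beta-2m'\frac{w'}{w}.
\end{equation}
\end{lemma}
\begin{proof}
Set $h=1-4\theta^2/\pi^2$. By the product formula for the cosine, $u/h$ decreases from $1$ to $\pi/4$ on
$[0,\pi/2)$. Hence the functions $w_-=\frac32u$ and $w_+=\frac{15}{8}h$ satisfy $w_-\le w_+\le\frac52u$.
The function
$$
N(\theta,z)=\frac{2u}{\sqrt{\max(z,w_-(\theta))}},\qquad N(\pm\pi/2,z)=0,
$$
is continuous, bounded and nonincreasing in $z$. By Schauder's fixed point theorem, the equation
$-w''=N(\theta,w)$ has an even $C^2$ solution which vanishes at $\pm\pi/2$. Now
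$$
-w_-''=\frac32u\le2\sqrt{\frac23}\,u\le N(\theta,w_-),\qquad
-w_+''=\frac{15}{\pi^2}>\frac32>2\sqrt{\frac{8}{15}}\ge N(\theta,w_+).
$$
On a component of $\{w<w_-\}$ the function $w-w_-$ would be negative and concave with zero boundary values,
which is impossible. So $w\ge w_-$, and similarly $w\le w_+$. Therefore $w$ solves \eqref{ode}, and
$v=w/u=1/m$ takes its values in $[3/2,5/2]$. The bounds for $\beta=2v^{-3/2}u^{-1/2}$ follow.

The function $u^2v'=w'\cos\theta+w\sin\theta$ vanishes at $\pi/2$, and
$$
(u^2v')'=u(w''+w)=-ug\qquad\text{with}\quad g=2\sqrt{u/v}-vu .
$$
Maximizing in $u$ gives $g\le v^{-2}\le 4/9$. Since $\sqrt u\ge u$, we also have
$g\ge(2v^{-1/2}-v)u\ge-5/4$. So, for $0\le\theta<\pi/2$,
$$
u^2|v'|\le\frac54\int_\theta^{\pi/2}\cos\vartheta\dd\vartheta=\frac54(1-\sin\theta)\le\frac54u^2 .
$$
Thus $|m'/m|=|v'/v|\le5/6$. Finally, \eqref{mode} follows from $(mw)''+mw=0$ and $w''=-\beta w$.
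\end{proof}

In particular $m$ extends to a Lipschitz function on $[-\pi/2,\pi/2]$, and
\begin{equation}\label{wbounds2}
\Big|\frac{w'}{w}\Big|+|m''|\les\frac1u,\qquad \Big|w'\Big(\pm\frac\pi2\Big)\Big|\ge\frac32 .
\end{equation}

The next lemma is a standard consequence of parabolic regularity. We write $\cC_r=\cC_r(0,0)$.

\begin{lemma}\label{L:compact}
In this statement, each solution is either proper in the cylinder under consideration, or a regular
ancient solution.
\begin{enumerate}[i)]
\item If $M\le2$ in $\cC_1$, then, at a point located at $(0,0)$, each $\partial_s^j\kappa$ is bounded by a constant
depending only on $j$.
\item Let $\gamma_n$ be solutions such that $M\le2$ in $\cC_n$, and $M(p_n)=1$ at a point $p_n$ located at $(0,0)$.
After a reparametrization sending $p_n$ to $(0,0)$, a subsequence converges in
$C^\infty_{\rm loc}((-\infty,0]\times\R)$ to a regular ancient solution with $M(0,0)=1$.
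\end{enumerate}
\end{lemma}
\begin{proof}
Under either assumption, arcs and backward trajectories can be continued as long as they stay in the cylinder.
There, \eqref{evol} gives
$$
|\partial_t\gamma|\le8,\qquad|\partial_t\theta|\le16,\qquad\big|\partial_t\log|\partial_\alpha\gamma|\big|\le16
$$
along trajectories.

$i)$ By these bounds and $|\kappa|\le2$, an arc around the given point is the graph of a function $f$ over the
tangent line, with $|f_x|\le1$, on a backward space-time rectangle of fixed size. On this rectangle
$f,f_x,\ldots,\partial_x^5f$ and $f_t$ are bounded. By interpolation, $f_x$, $f_{xx}$ and $f_{xxx}$ are
uniformly H\"older continuous in $(t,x)$. Equation \eqref{SDg} has the form
$$
f_t+(1+f_x^2)^{-2}f_{xxxx}=F(f_x,f_{xx},f_{xxx})
$$
with $F$ smooth. The interior Schauder estimates for linear parabolic equations~\cite{Solonnikov}, applied
repeatedly, bound all the derivatives of $f$ on a smaller backward rectangle.

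$ii)$ Parametrize $\gamma_n$ by trajectories, labelled by the arclength $\alpha$ from $p_n$ at time $0$.
For $n\ge2$ this parametrization is defined when $|\alpha|+8|t|\le n/2$, and there $i)$ bounds each
$\partial_s^j\kappa$ uniformly. Differentiating the equation
$\partial_t\log|\partial_\alpha\gamma_n|=\kappa\kappa_{ss}$ in $\alpha$ and integrating in time, we bound by
induction all the derivatives of $\gamma_n$ on compact sets. We conclude with the Arzel\`a--Ascoli theorem.
\end{proof}

We shall use two pseudo-distances between the points of a solution:
$$
d_1(p,p')=\max\big(|t-t'|^{1/4},|x(p)-x(p')|\big),\quad
d_2(p,p')=\max\big(|t-t'|^{1/4},|\gamma(p)-\gamma(p')|\big).
$$
Denote by $B_i(p,r)=\{p'\,;\,t'\le t,\ d_i(p,p')\le r\}$ the backward balls. The following lemma is a form of
the doubling lemma of~\cite{PQS}.

\begin{lemma}\label{L:doubling}
Let $i\in\{1,2\}$ and $n\ge1$. Assume that $M(p)>0$ and that $M$ is bounded on $B=B_i(p,2n/M(p))$. Then there is
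a point $p'$ such that $M(p')\ge M(p)$, the ball $B_i(p',n/M(p'))$ is contained in $B$, and $M\le2M(p')$ on this ball.
\end{lemma}
\begin{proof}
Set $p_0=p$. As long as it is possible, choose $p_{k+1}\in B_i(p_k,n/M(p_k))$ with $M(p_{k+1})>2M(p_k)$.
The sum of the radii is at most $2n/M(p)$, so all these balls lie in $B$. The process stops because $M$ is bounded on $B$.
\end{proof}

A limit of graphs may have vertical tangents, and infinite length over a bounded interval. The last lemma
shows that its nearly vertical parts carry little curvature.

\begin{lemma}\label{L:vertical}
Consider a regular ancient solution with $|\theta|\le\pi/2$. At each time, set
$\sigma(s)=\int_{s-1}^{s+1}u\dd s'$. Then, with constants $A_j$ and $A$ depending on the solution but not on time,
$$
|\partial_s^j\kappa|\le A_j\sigma^{1/2},\qquad \kappa^2\le Au\,\sigma^{1/2},\qquad
\int_{|x|\le R}\sigma\dd s\le4(R+1).
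$$
\end{lemma}
\begin{proof}
Fix $s$ and set $I=[s-1,s+1]$. By symmetry we may assume that $\theta(s)\ge0$. Set $h=\pi/2-\theta\ge0$.
If $\theta\ge0$ on $I$, then $h\le\frac\pi2u$ on $I$. Otherwise $\theta$ vanishes in $I$, and $\sigma(s)$ is bounded below
since $\kappa$ is bounded. In both cases $\|h\|_{L^1(I)}=O(\sigma(s))$. The Gagliardo--Nirenberg inequality gives, for $j\ge0$,
$$
\|h^{(j)}\|_{L^\infty(I)}\le C(j)\|h\|_{L^1(I)}^{1/2}\|h\|_{C^{2j+1}(I)}^{1/2}=O(\sigma(s)^{1/2}),
$$
which proves the first estimate. The second one is Glaeser's inequality~\cite{Glaeser}. Indeed, if $H$ bounds $h$ and
$|h''|$ on $I$, then Taylor's formula and $h\ge0$ give $|h'(s)|\le h(s)/\ell+H\ell/2$ for $0<\ell\le1$.
Optimizing in $\ell$, we get $h'(s)^2\les Hh(s)\les Hu(s)$. For the third estimate, use Fubini's theorem,
$|x_s|\le1$, and $\int_{|x|\le R+1}u\dd s\le2(R+1)$, which holds because $x$ is nondecreasing in $s$.
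\end{proof}

\section{Energy estimate}\label{S:energy}

Here we prove statement $i)$ of Theorem~\ref{T1} together with a localized version. By \eqref{evol},
\begin{equation}\label{dE}
\partial_t\big(m\kappa^2\dd s\big)=\big(2m\kappa V_{ss}+m'\kappa^2V_s+m\kappa^3V\big)\dd s .
\end{equation}
The first variation of $\int m\kappa^2\dd s$ is therefore $\int V\cW\dd s$, where
$$
\cW=(2m\kappa)_{ss}-(m'\kappa^2)_s+m\kappa^3=2m\kappa_{ss}+4m'\kappa\kappa_s+(m''+m)\kappa^3 .
$$

\begin{notation}
Where $|\theta|<\pi/2$, we compare the curvature with that of the translating arc by setting
$$
q=\frac{\kappa}{\sqrt w},\qquad S=\sqrt w\,q_s=\kappa_s-\frac{w'}{2w}\kappa^2 .
$$
Then
\begin{equation}\label{PQq}
P=\kappa_{ss}+uq^3,\qquad Q=\kappa S=wqq_s .
\end{equation}
\end{notation}

All our results rest on the following identity.

\begin{prop}\label{P:identity}
On any smooth arc with $|\theta|<\pi/2$,
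\begin{equation}\label{identity}
\kappa_{ss}\cW=\cD-\partial_s\big(m\beta\kappa^2Q\big),
\end{equation}
and
\begin{equation}\label{positive}
P^2+u^{-1/2}Q^2\les\cD .
\end{equation}
\end{prop}
\begin{proof}
Set $a=w'/w$ and $\ell=m'/m$. It follows from \eqref{mode} that
\begin{equation}\label{WPQ}
\cW=2mP+4m'Q .
\end{equation}
Next, $u\cW$ is an exact derivative, which reflects the invariance under vertical translations.
Indeed, $a'=-\beta-a^2$, so
$$
S_s=\kappa_{ss}-a\kappa\kappa_s+\tfrac12(\beta+a^2)\kappa^3=P-aQ .
$$
Since $um=m^2w$, we have $(um)_s=um(2\ell+a)\kappa$. Consequently
$$
\partial_s(2umS)=2um\big(P-aQ+(2\ell+a)Q\big)=u\cW .
$$
By \eqref{PQq}, we deduce that
$$
\kappa_{ss}\cW=P\cW-q^3\partial_s(2umS)=P\cW+6umq^2q_sS-\partial_s\big(2umq^3S\big).
$$
As $\beta=2uw^{-3/2}$, we have $6umq^2q_sS=3m\beta Q^2$ and $2umq^3S=m\beta\kappa^2Q$.
With \eqref{WPQ}, this proves \eqref{identity}.

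To prove \eqref{positive}, complete the square:
$$
\cD=m\big(2(P+\ell Q)^2+(3\beta-2\ell^2)Q^2\big).
$$
By \eqref{wbounds} and $u\le1$, we have
$3\beta-2\ell^2\ge\big(\frac32-\frac{25}{18}\big)u^{-1/2}=\frac19u^{-1/2}$, and the result follows.
\end{proof}

Since $V=-\kappa_{ss}$, integrating \eqref{dE} and \eqref{identity} over one period gives \eqref{lyap}.

\smallbreak

We next compare $\cD$ with the coercive quantity
$$
J=\kappa_{ss}^2+|\kappa_s|^3+u^{-5/2}\kappa^6 .
$$
By definition,
\begin{equation}\label{byJ}
|\kappa|\le u^{5/12}J^{1/6},\qquad|\kappa_s|\le J^{1/3},\qquad|\kappa_{ss}|\le J^{1/2}.
\end{equation}
The following Hardy-type inequality, in the spirit of those of Bernis~\cite{Bernis}, says that the only term
not controlled by the dissipation is $\int\kappa^6\dd x$.

\begin{lemma}\label{L:Hardy}
There are absolute constants $C,C'$ such that, where $|\theta|<\pi/2$,
$$
J\le C(\cD+u\kappa^6)+\partial_sG\qquad\text{with}\quad G=\kappa\kappa_s|\kappa_s|-C'uq^5\sin\theta .
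$$
Moreover, $|G|\les J^{5/6}$.
\end{lemma}
\begin{proof}
Set $Z=\kappa q^5=w^{-5/2}\kappa^6$, which is comparable to $u^{-5/2}\kappa^6$. By \eqref{PQq},
$$
-\partial_s(uq^5\sin\theta)=(1-2u^2)Z-5u\,w^{-5/2}\kappa^3Q\sin\theta .
$$
The last term is bounded by $\frac14Z+25u^2w^{-5/2}Q^2$, and $u^2w^{-5/2}Q^2\les\cD$ by \eqref{positive}.
Also, $2u^2Z\le\frac14Z$ if $u^2\le1/8$, and $2u^2Z\les u\kappa^6$ otherwise. Hence
\begin{equation}\label{Zbound}
Z\le-2\partial_s(uq^5\sin\theta)+C(\cD+u\kappa^6).
\end{equation}
The definitions of $P$ and $Q$, with \eqref{wbounds}, \eqref{wbounds2} and \eqref{positive}, give
$\kappa_{ss}^2+\kappa^2\kappa_s^2\les\cD+Z$. Since
$$
|\kappa_s|^3=\partial_s\big(\kappa\kappa_s|\kappa_s|\big)-2\kappa|\kappa_s|\kappa_{ss},
$$
we obtain $J\le\partial_s(\kappa\kappa_s|\kappa_s|)+C(\cD+Z)$. Combining this with \eqref{Zbound} proves
the inequality. Finally, $|G|\les|\kappa|\kappa_s^2+u^{-3/2}|\kappa|^5\les J^{5/6}$ by \eqref{byJ}.
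\end{proof}

Consider now a regular ancient solution with $|\theta|\le\pi/2$. Notice that $\kappa=0$ wherever $u=0$, since
$\theta$ has an extremum there. On this set we give the value $0$ to $\cD$, $J$, $G$ and to the other expressions which have been
defined only for $u>0$. Set
$$
\Sigma_R=\{-R^4\le t\le0,\ |x|\le R\},\qquad \mathrm{d}\mu=\cD\dd s\dd t,\qquad
Y(R)=1+R\iint_{\Sigma_R}J\dd s\dd t .
$$
There is no restriction on $y$ in $\Sigma_R$. We have no bound on the length of the curve in this region, but
\begin{equation}\label{volume}
\iint_{\Sigma_R}u\dd s\dd t\le2R^5 .
\end{equation}

\begin{prop}\label{P:local}
For such a solution, $Y(R)$ is finite and $Y(R)=O(R^6)$ as $R\to\infty$. For all $R>0$,
\begin{align}
R\,\mu(\Sigma_R)&\les Y(2R)^{5/6},\label{loc1}\\
Y(R)&\les R\,\mu(\Sigma_{2R})+R\iint_{\Sigma_{2R}}u\kappa^6\dd s\dd t+Y(2R)^{5/6}.\label{loc2}
\end{align}
\end{prop}
\begin{proof}
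\emph{First step: integrability.} Lemma~\ref{L:vertical} shows that $\kappa^2/u$ and all the $\partial_s^j\kappa$ are
$O(\sigma^{1/2})$. In view of \eqref{wbounds} and \eqref{wbounds2}, it follows that $J$, $\cD$, and all the integrands
and boundary terms which occur below are $O(\sigma)$. Since $\int_{|x|\le R}\sigma\dd s\le4(R+1)$, this gives
$Y(R)=O(R^6)$.

The functions $m'\kappa^2$, $m\beta\kappa^2Q$ and $G$ are continuous in $s$, vanish on $\{u=0\}$ and have bounded derivatives
on $\{u>0\}$. Hence they are Lipschitz, and so is $m(\theta)$. All the derivatives of $\theta$ vanish at the
non-isolated points of $\{u=0\}$. Therefore \eqref{dE}, \eqref{identity} and Lemma~\ref{L:Hardy} hold almost everywhere.
Recall finally that $\int_\R F_s\dd s=0$ when $F$ is Lipschitz and $F$, $F_s$ are integrable. This justifies the
integrations by parts of the next step.

\smallbreak
\emph{Second step: localization.} Let $0\le\eta(t,x)\le1$ be smooth, equal to $1$ on $\Sigma_R$ and to $0$ outside
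$\Sigma_{2R}$, with $R|\eta_x|+R^2|\eta_{xx}|+R^4|\eta_t|\les1$. On the curve,
$$
\eta_s=u\eta_x,\qquad\eta_{ss}=u^2\eta_{xx}-\kappa\eta_x\sin\theta,\qquad\dot\eta=\eta_t-V\eta_x\sin\theta,
$$
where $\dot\eta$ is the derivative along trajectories. Multiply \eqref{dE} by $\eta$, integrate by parts and use
\eqref{identity}. This gives
\begin{multline*}
\int\eta m\kappa^2\dd s\Big|_{t=0}+\iint\eta\,\cD\dd s\dd t\\
=\iint\Big(\dot\eta m\kappa^2+2\eta_{ss}m\kappa V+\eta_s\big(4m\kappa_sV+3m'\kappa^2V-m\beta\kappa^2Q\big)\Big)\dd s\dd t .
\end{multline*}
Up to an absolute constant, the last integrand is bounded by
$$
\frac{\kappa^2}{R^4}+\frac{u^2|\kappa\kappa_{ss}|}{R^2}
+\frac1R\Big(\kappa^2|\kappa_{ss}|+u|\kappa_s\kappa_{ss}|+u^{1/2}|\kappa^3\kappa_s|+u^{-1/2}|\kappa|^5\Big),
$$
and hence, thanks to \eqref{byJ} and $u\le1$, by
$$
R^{-4}J^{1/3}u^{2/3}+R^{-2}J^{2/3}u^{1/3}+R^{-1}J^{5/6}u^{1/6}.
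$$
By H\"older's inequality and \eqref{volume}, the integral over $\Sigma_{2R}$ of each of these terms is
$\les R^{-1}Y(2R)^{5/6}$. This proves \eqref{loc1}. To obtain \eqref{loc2}, multiply the inequality of
Lemma~\ref{L:Hardy} by $\eta$, integrate, and use $|\eta_sG|\les R^{-1}J^{5/6}u^{1/6}$ in the same way.
\end{proof}

\section{Curvature estimate}\label{S:curvature}

This section is devoted to statements $ii)$ and $iii)$ of Theorem~\ref{T1}. The missing ingredient is a bound for the second
term on the right of \eqref{loc2}.

\begin{prop}\label{P:L6}
For every regular ancient solution with $|\theta|\le\pi/2$ and every $R>0$,
$$
\iint_{\Sigma_R}u\kappa^6\dd s\dd t\les\mu(\Sigma_{2R})+\frac1R .
$$
\end{prop}

The idea is that a point of large curvature forces a definite amount of dissipation in its recent past.
We first determine the curves which do not dissipate.

\begin{lemma}\label{L:rigid}
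Let $\theta\in C^\infty(\R)$ satisfy $|\theta|\le\pi/2$, and assume that $\cD=0$ on $\{u>0\}$. Then $\theta$ is constant.
\end{lemma}
\begin{proof}
Suppose not, and let $I$ be a component of $\{\kappa\ne0\}$. On $I$ we have $u>0$, and $P=Q=0$ by \eqref{positive}.
By \eqref{PQq}, $q$ is equal to a constant $q_1\neq0$ on $I$, that is,
$$
\theta_s=q_1\sqrt{w(\theta)} .
$$
Since $w^{-1/2}$ is integrable, $I$ is bounded. At its right endpoint $s_1$ the curvature vanishes, so
$\theta(s_1)=\pm\pi/2$. Furthermore $\kappa_s(s_1)=\frac12q_1^2w'(\theta(s_1))\ne0$ by \eqref{wbounds2}.
Thus $\kappa$ changes sign at $s_1$, and just after $s_1$ the function $q$ is equal to a constant $q_2$ with $q_1q_2<0$.

Now $u\sim\frac12|\kappa_s(s_1)|(s-s_1)^2$ as $s\to s_1$, and the equation $P=0$ reads $\kappa_{ss}=-q^3u$.
So $\kappa_{ss}/(s-s_1)^2$ has nonzero limits of opposite signs on the two sides of $s_1$. This contradicts the smoothness
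of $\kappa_{ss}$.
\end{proof}

\begin{lemma}\label{L:cost}
There is an absolute constant $K$ such that, for every regular ancient solution with $|\theta|\le\pi/2$ and every
point $p$ with $M(p)>0$,
$$
\mu\big(B_1(p,K/M(p))\big)\ge M(p)/K .
$$
\end{lemma}
\begin{proof}
Otherwise, for each $n\ge1$, the inequality with $K=2n$ fails for some solution and some point $p$. Since $M$ is bounded,
Lemma~\ref{L:doubling} applies. Rescale at the point $p'$ which it provides, and discard the positive times.
As $\mu$ scales like the inverse of a length, we obtain, after reparametrization, regular ancient solutions $\gamma_n$ such that
$$
|\theta|\le\frac\pi2,\qquad M(0,0)=1,\qquad M\le2\ \text{ on }\Sigma_n,\qquad\mu(\Sigma_n)\le\frac1{2n}.
$$
By Lemma~\ref{L:compact}, a subsequence converges to a regular ancient solution with $|\theta|\le\pi/2$ and $M(0,0)=1$.
The nonnegative functions $\cD$ converge locally uniformly on the set where $u>0$ for the limit. Hence $\cD=0$ on this set,
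including at $t=0$ by continuity. By Lemma~\ref{L:rigid}, the limit curve at time $0$ is a line, which contradicts
$M(0,0)=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:L6}]
Recall that $|\kappa|\le M$. By \eqref{volume}, the points where $M\le K/R$ contribute at most $2K^6/R$.
To each of the other points $p\in\Sigma_R$, associate the rectangle $\Pi_p$ of the $(t,x)$-plane which defines
$B_1(p,K/M(p))$. It is contained in the rectangle which defines $\Sigma_{2R}$, and its size is bounded below because $M$ is bounded.

Sort these points into the finitely many classes $\{2^k\le M<2^{k+1}\}$. Going through the classes by
\emph{decreasing} $k$, select in each of them a maximal family of rectangles which are disjoint from one another and from those
already selected. We obtain finitely many points $p_i$ with disjoint rectangles, so Lemma~\ref{L:cost} gives
\begin{equation}\label{sumM}
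\sum_iM(p_i)\le K\mu(\Sigma_{2R}).
\end{equation}
By maximality, every $\Pi_p$ meets some $\Pi_{p_i}$ with $M(p_i)\ge M(p)/2$. For this index, $d_1(p,p_i)\le3K/M(p)$. Therefore
$$
M(p)^6\le\sum_i\min\Big(2M(p_i),\frac{3K}{d_1(p,p_i)}\Big)^6 .
$$
The right side depends only on $(t,x)$. Since $x$ is monotone in $s$, its integral against $u\dd s\dd t$ is at most its
integral against $\mathrm{d}x\dd t$ on the plane. A ball of radius $r$ for $d_1$ has area $4r^5$, so the integral of the $i$-th term
is $\les M(p_i)$. We conclude with \eqref{sumM}.
\end{proof}

\begin{proof}[Proof of statement $ii)$ of Theorem~\ref{T1}]
Assume first that $|\theta|\le\pi/2$. Combine \eqref{loc2}, Proposition~\ref{P:L6} and \eqref{loc1}. As $Y$ is nondecreasing and
$Y\ge1$, we get
$$
Y(R)\le C\,Y(8R)^{5/6}
$$
for an absolute constant $C\ge1$. By iteration, $Y(R)\le C^6\,Y(8^nR)^{(5/6)^n}$ for all $n$. The last factor tends to $1$,
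because $Y$ has polynomial growth. Hence
$$
\iint_{\Sigma_R}J\dd s\dd t\le\frac{C^6}{R}.
$$
Letting $R\to\infty$, we find that $\kappa=0$, and so $V=0$.

Suppose now that no $\delta>0$ has the required property. After rotations, there are regular ancient solutions $\gamma_n$ with
$|\theta|\le\pi/2+1/n$ and $\kappa\not\equiv0$. Rescale $\gamma_n$ at a point where $M\ge\frac12\sup M$, and discard the positive
times. Lemma~\ref{L:compact} yields a regular ancient solution with $|\theta|\le\pi/2$ and $M(0,0)=1$. This contradicts the
case just treated.
\end{proof}

\begin{proof}[Proof of statement $iii)$ of Theorem~\ref{T1}]
We claim that $rM(p)\les1$ for every point $p$ located at $(t_0,X_0)$. If not, for each $n$ there is a solution which satisfies
the assumptions and for which $rM(p)\ge2n$. By properness, $M$ is bounded on $B_2(p,r)$. Apply Lemma~\ref{L:doubling} with
$i=2$, rescale at $p'$, and use Lemma~\ref{L:compact}. The limit is a regular ancient solution which is not a line.
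By statement $ii)$, its tangent angle has oscillation larger than $\pi+\delta$ on some compact rectangle of
$(-\infty,0]\times\R$. The same is true of the rescaled solutions for $n$ large. By the intermediate value theorem,
their tangents cover a closed arc of length $\pi+\delta$, contrary to the assumption. This proves the claim.

Applying the claim at all the points of $B_2(p,r/2)$, with radius $r/2$, we get $M\les1/r$ on this ball.
The estimates for all the derivatives now follow from part $i)$ of Lemma~\ref{L:compact} and scaling.
\end{proof}

\section{Cauchy problem}\label{S:Cauchy}

It remains to prove Theorems~\ref{T:Cauchy} and~\ref{T:closed}. We use the classical local theory (see~\cite{EMS,DKS}):
a smooth immersed curve, closed or periodic, generates a smooth solution for a short time; this solution is unique up to
reparametrization and depends continuously on the initial curve in $C^\infty$. In both cases this follows by writing the
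solution as a normal graph, which gives a quasilinear parabolic equation on a circle.

We also use the following consequence of \eqref{evol}. If $T<\infty$ and if each $\partial_s^j\kappa$ is bounded for $t$ close to $T$,
then, as in the proof of Lemma~\ref{L:compact}, the parametrization by trajectories converges smoothly to an immersion
as $t\to T$. The curve can then be continued beyond $T$.

\subsection{Continuation and global existence}

Assume that $T<\infty$. By \eqref{universal} and the previous remark, the graphs converge smoothly to a periodic curve with
$|\theta|\le\pi/2$. If $\max|\theta|<\pi/2$ on this curve, then its continuation is a graph for a short time, which
contradicts the maximality of $T$. This proves statement $i)$ of Theorem~\ref{T:Cauchy}.

For statement $ii)$, observe that $\cL$ is nonincreasing, and that so is $\cE$ by \eqref{lyap}. Since $f$ is periodic,
$|\theta|$ goes from $0$ to its maximum and back to $0$ within one period. The Cauchy--Schwarz inequality gives
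$$
2\int_0^{\max|\theta(t)|}\sqrt{m(\vartheta)(1-\cos\vartheta)}\dd\vartheta
\le\int\sqrt{m(1-\cos\theta)}\,|\kappa|\dd s\le\sqrt{\cE(f_0)\cL(f_0)} .
$$
If the right side is less than $c_*$, the slope is bounded on $[0,T)$, and $T=\infty$ by statement $i)$.
The curvature tends to $0$ by \eqref{universal}, so $f(t)$ converges to its mean value.

Let us show that $c_*$ is optimal. Let $\theta_*(s)$ be the even function such that $\theta_*(0)=\pi/2$ and
$$
\sqrt{m(\theta_*)}\,\partial_s\theta_*=-\sqrt{1-\cos\theta_*}\qquad\text{for }s>0 .
$$
It decays exponentially, and both integrals $\cE$ and $\cL$, taken over $\R$, are equal to $c_*$ for this angle function.
They are continuous for the $H^1(\R)$ norm among angle functions with values in $[-\pi/2,\pi/2]$.
Approximate $\theta_*$ in $H^1$ by a smooth compactly supported function $\theta_1$, with $0\le\theta_1<\pi/2$ for $s\ne0$ and
$\theta_1=\pi/2-s^4$ near $0$. Fix a smooth nonzero function $0\le\chi\le1$ supported in $(0,1)$, and a point $s_0$ to the right of the
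support of $\theta_1$. For $\varrho\in[1/2,1]$ and $\epsilon>0$ small, set
$$
\theta^\varrho(s)=\varrho\,\theta_1(s)-\epsilon\chi\big(\lambda(s-s_0)\big),
$$
where $\lambda>0$ is determined by $\int\sin\theta^\varrho\dd s=0$. Then $\lambda$ is continuous in $\varrho$ and comparable to
$\epsilon$, so the last term is $O(\sqrt\epsilon)$ in $H^1$. Repeating $\theta^\varrho$ with a large fixed period in $s$, we obtain
horizontally periodic curves, which we may dilate to a common period. They are graphs for $\varrho<1$, and for $\varrho$ close to
$1$ the product $\cE\cL$ is as close to $c_*^2$ as we wish.

For $\varrho=1$ we have $\partial_t\theta=-\theta_{ssss}>0$ at the point where $\theta=\pi/2$. So $\max\theta>\pi/2$ at some small
positive time. By continuous dependence the same holds for $\varrho$ close to $1$, and therefore $T<\infty$ for these graphs.
This last step is the usual way of losing a geometric property under a fourth order flow, compare~\cite{GI1,EMP}.

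\subsection{Overturning}

We now prove statement $iii)$ of Theorem~\ref{T:Cauchy}. The mechanism is that \eqref{universal} forces the top of the bump to
widen, which a graph cannot do without gaining area.

By scaling and translation, assume that $b-a=1$ and $f_0(a)=f_0(b)=0$. Changing $f$ into $-f$ and shrinking the interval if
necessary, we may assume that $b-a\le1$, $f_0\ge0$ on $[a,b]$, and $H=\max_{[a,b]}f_0\ge\Lambda$. Set $t_1=(2C_0)^4$ and suppose that
$T>t_1$. Below, $C$ denotes various absolute constants.

By \eqref{universal} we have $|V|\le C_2t^{-3/4}$, so trajectories move by at most $C$ during $[0,t_1]$. Let $a(t)$ and $b(t)$ be
the abscissas of the trajectories issued from $(a,0)$ and $(b,0)$, and set $\mathcal{A}(t)=\int_{a(t)}^{b(t)}f\dd x$. Since
$f_t=-\partial_x\kappa_s$,
$$
|\mathcal{A}'(t)|\le2\|\kappa_s\|_{L^\infty}+C\|V\|_{L^\infty}\les t^{-1/2}+t^{-3/4}.
$$
Hence $\mathcal{A}(t_1)\le H+C$.

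At time $t_1$, the interval $[a(t_1),b(t_1)]$ has length at most $C$. On this interval $f\ge-C$ and $\max f\ge H-C$, while
$|f|\le C$ at the endpoints. If $\Lambda$ is large, the maximum is attained at an interior point, where $\theta=0$, and the arc of
length $4$ centered at this point lies over the interval. Since $|\kappa|\le C_0t_1^{-1/4}=1/2$, on this arc we have
$\cos\theta\ge\cos1\ge1/2$ and $f\ge H-C$. Its horizontal extent is thus at least $2$, and $\mathcal{A}(t_1)\ge2H-C$.

The two bounds for $\mathcal{A}(t_1)$ are incompatible when $\Lambda$ is large. So $T\le t_1$, and it suffices to require in addition that
$\Lambda\ge t_1$. The proof of Theorem~\ref{T:Cauchy} is complete.

\subsection{Closed curves}

We finally prove Theorem~\ref{T:closed}. Orient the curves positively, and suppose that $T<\infty$.

Assume first that, for $t$ close to $T$, the domain $\Omega(t)$ is star-shaped with respect to a fixed point $O$, and
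$|\gamma-O|\ge d>0$. Then $\det(\gamma-O,\tau)\ge0$. Let $r<d$ and consider a disc of radius $r$ centered at a point of the curve.
In this disc the direction of $\gamma-O$ varies by at most $2\arcsin(r/d)$. So the tangents in the corresponding cylinder lie in an
arc of length $\pi+2\arcsin(r/d)$, which is less than $\pi+\delta$ if $r$ is small. Statement $iii)$ of Theorem~\ref{T1} shows that each
$\partial_s^j\kappa$ is bounded for $t$ close to $T$. The solution can therefore be continued, a contradiction.

The convex case reduces to the previous one. The area $|\Omega|$ is constant, and
$$
\bigg|\ddt\int_{\Omega(t)}X\dd X\bigg|=\bigg|\int\tau\kappa_s\dd s\bigg|\le L(0)^{1/2}\,|L'(t)|^{1/2},
$$
which is integrable on $(0,T)$. So the centroid of $\Omega(t)$ converges to a point $O$ as $t\to T$. By a classical theorem of
Minkowski, the distance from the centroid of a planar convex body to a supporting line is at least one third of the width in the
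normal direction. Each width is at least $|\Omega|/L(0)$. For $t$ close to $T$, the point $O$ thus belongs to $\Omega(t)$ and is
at distance at least $|\Omega|/(4L(0))$ from $\gamma(t)$. Being convex, $\Omega(t)$ is star-shaped with respect to $O$, and the
first case applies. \qed

\begin{thebibliography}{99}

\bibitem{Asai} T.~Asai.
Quasilinear parabolic equation and its applications to fourth order equations with rough initial data.
\emph{J. Math. Sci. Univ. Tokyo}, 19:507--532, 2012.

\bibitem{BDR} P.~Baras, J.~Duchon and R.~Robert.
\'Evolution d'une interface par diffusion de surface.
\emph{Comm. Partial Differential Equations}, 9:313--335, 1984.

\bibitem{Bernis} F.~Bernis.
Integral inequalities with applications to nonlinear degenerate parabolic equations.
In \emph{Nonlinear Problems in Applied Mathematics}, pages 57--65. SIAM, 1996.

\bibitem{Chou} K.-S.~Chou.
A blow-up criterion for the curve shortening flow by surface diffusion.
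\emph{Hokkaido Math. J.}, 32:1--19, 2003.

\bibitem{DKS} G.~Dziuk, E.~Kuwert and R.~Sch\"atzle.
Evolution of elastic curves in $\R^n$: existence and computation.
\emph{SIAM J. Math. Anal.}, 33:1228--1245, 2002.

\bibitem{EGMWW} M.~Edwards, A.~Gerhardt-Bourke, J.~McCoy, G.~Wheeler and V.-M.~Wheeler.
The shrinking figure eight and other solitons for the curve diffusion flow.
\emph{J. Elasticity}, 119:191--211, 2015.

\bibitem{EG} C.~M.~Elliott and H.~Garcke.
Existence results for diffusive surface motion laws.
\emph{Adv. Math. Sci. Appl.}, 7:467--490, 1997.

\bibitem{EMP} C.~M.~Elliott and S.~Maier-Paape.
Losing a graph with surface diffusion.
\emph{Hokkaido Math. J.}, 30:297--305, 2001.

\bibitem{EMS} J.~Escher, U.~F.~Mayer and G.~Simonett.
The surface diffusion flow for immersed hypersurfaces.
\emph{SIAM J. Math. Anal.}, 29:1419--1433, 1998.

\bibitem{GI1} Y.~Giga and K.~Ito.
On pinching of curves moved by surface diffusion.
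\emph{Commun. Appl. Anal.}, 2:393--405, 1998.

\bibitem{GI2} Y.~Giga and K.~Ito.
Loss of convexity of simple closed curves moved by surface diffusion.
In \emph{Topics in Nonlinear Analysis}, pages 305--320. Birkh\"auser, 1999.

\bibitem{Glaeser} G.~Glaeser.
Racine carr\'ee d'une fonction diff\'erentiable.
\emph{Ann. Inst. Fourier}, 13:203--210, 1963.

\bibitem{JM} A.~J\"ungel and D.~Matthes.
An algorithmic construction of entropies in higher-order nonlinear PDEs.
\emph{Nonlinearity}, 19:633--659, 2006.

\bibitem{KL} H.~Koch and T.~Lamm.
Geometric flows with rough initial data.
\emph{Asian J. Math.}, 16:209--235, 2012.

\bibitem{MR} T.~Miura and F.~Rupp.
Embeddedness and graphicality of the elastic flow for complete curves.
arXiv prepr., 2025.

\bibitem{Mullins} W.~W.~Mullins.
Theory of thermal grooving.
\emph{J. Appl. Phys.}, 28:333--339, 1957.

\bibitem{PQS} P.~Pol\'a\v{c}ik, P.~Quittner and P.~Souplet.
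Singularity and decay estimates in superlinear problems via Liouville-type theorems. Part II: Parabolic equations.
\emph{Indiana Univ. Math. J.}, 56:879--908, 2007.

\bibitem{RW} P.~Rybka and G.~Wheeler.
A classification of solitons for the surface diffusion flow of entire graphs.
arXiv prepr., 2024.

\bibitem{Solonnikov} V.~A.~Solonnikov.
On boundary value problems for linear parabolic systems of differential equations of general form.
\emph{Trudy Mat. Inst. Steklov.}, 83:3--163, 1965.

\bibitem{Wheeler} G.~Wheeler.
On the curve diffusion flow of closed plane curves.
\emph{Ann. Mat. Pura Appl.}, 192:931--950, 2013.

\end{thebibliography}

\end{document}
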